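\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\SLtwoC}{\mathrm{SL}(2,{\mathbf C})}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ergodicity outside the Bowditch set]{Ergodicity outside the Bowditch set for $\SLtwoC$-characters of the once punctured torus group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of the once punctured torus acts ergodically on the set of $\SLtwoC$-characters of peripheral trace $\tau$ which fail the Bowditch conditions, whenever $|\tau+2|>12$ and $\tau\notin[2,\infty)$. For every $\tau\notin[2,\infty)$, and also for the cubic surfaces of the four-holed sphere with non-real coefficients, we show that the characters with a nonzero Lyapunov exponent form a single ergodic component of positive volume.
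\end{abstract}

\maketitle

\section{{\bf Introduction}}\label{s:intro}

Let $T$ be a once punctured torus. McShane's identity \cite{mcshane} for the simple closed geodesics of $T$ was extended to complex representations of $\pi_1(T)$ by Bowditch \cite{bowditch} in the type-preserving case, and by Tan, Wong and Zhang \cite{twz} for general peripheral trace. Hu, Tan and Zhang \cite{htz} later found a different identity in the same generality. All of these identities hold on one open set of characters, the Bowditch set, where the mapping class group acts properly discontinuously.

The basic question about the remaining characters is whether the action on them is ergodic. For real characters, Goldman \cite{goldman2003} determined the proper and the ergodic parts of the action; see \cite{goldman2006,cms} for surveys. For complex characters, Ng and Tan \cite{ngtan} asked, in the type-preserving case, whether the interior of the complement of the Bowditch set contains a dense orbit, whether most orbits are dense, and whether the action is ergodic. Since then, single mapping classes have been studied by Cantat \cite{cantat}, and stationary probability measures by Cantat, Dupont and Martin-Baillon \cite{cdm}. The closest earlier result is that of Rebelo and Roeder \cite{rr}, who found one dense orbit in the Julia set of the action. Apart from the case of reducible characters, we know of no published ergodicity theorem for the volume on these complex surfaces.

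In this paper we answer the three questions, for the whole complement of the Bowditch set, when the peripheral trace lies outside an explicit disk and a real ray. Inside the disk we obtain a canonical ergodic component.

Fix a free basis $\{a,b\}$ of $\pi_1(T)$. The traces $x,y,z$ of $a,b,ab$ identify the characters with {\it peripheral trace} $\tr\rho(aba^{-1}b^{-1})=\tau$ with the points of
\[
S_\tau=\{(x,y,z)\in\CC^3 : x^2+y^2+z^2-xyz=\mu\},\qquad \mu=\tau+2 .
\]
The mapping class group $\Gamma$ acts on $S_\tau$ through the group generated by $(x,y,z)\mapsto(x,z,xz-y)$ and the cyclic permutation. It preserves the form $\varpi=dx\wedge dy/(2z-xy)$, and hence the volume $\vol=\varpi\wedge\overline\varpi$.

Write $\Omega$ for the set of essential simple closed curves in $T$, up to isotopy. The {\it Bowditch set} $\BB_\tau\subset S_\tau$ consists of the characters for which no element of $\Omega$ has trace in $[-2,2]$, and only finitely many have trace of modulus at most $2$. Our main theorem is the following.

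\begin{thm}\label{thm:main}
Suppose that $|\tau+2|>12$ and $\tau\notin[2,\infty)$. Then $S_\tau\setminus\BB_\tau$ has positive volume, and every finite index subgroup of $\Gamma$ acts ergodically on it. Almost every orbit in $S_\tau\setminus\BB_\tau$ is dense in $S_\tau\setminus\BB_\tau$.
\end{thm}

For these $\tau$, therefore, the action is properly discontinuous on $\BB_\tau$ and ergodic on its complement. Almost every character either satisfies the identities above or has simple traces which are dense in $\CC$.

For general $\tau$, let $J\subset S_\tau\setminus\BB_\tau$ be the closure of the set of characters for which some element of $\Omega$ has trace in $(-2,2)$.

\begin{thm}\label{thm:all}
Suppose that $\tau\notin[2,\infty)$. There is a $\Gamma$-invariant measurable set $H\subset J$ of positive volume, unique up to null sets, such that:
\begin{itemize}
\item[(i)] every finite index subgroup of $\Gamma$ acts ergodically on $H$;
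\item[(ii)] almost every orbit in $H$ is dense in $J$;
\item[(iii)] on the complement of $H$, the group $\Gamma$ preserves a measurable field which assigns to almost every point a complex tangent line, a pair of such lines, or a Hermitian metric.
\end{itemize}
\end{thm}

The set $H$ is defined in \S\ref{s:prelim} by the positivity of a Lyapunov exponent.

The relative character varieties of the four-holed sphere are, after a change of sign of the coordinates, the cubic surfaces
\begin{equation}\label{eqn:cubic}
S:\quad x^2+y^2+z^2-xyz=Ax+By+Cz+\mu .
\end{equation}
Let $D_x$ be the involution $y\mapsto xz+B-y$ followed by the involution $z\mapsto xy+C-z$, and define $D_y,D_z$ cyclically. These Dehn twists preserve $\varpi=dx\wedge dy/(2z-xy-C)$. They generate the pure mapping class group, whose action is the monodromy of the sixth Painlev\'e equation \cite{cantatloray}. Theorem \ref{thm:all} is the case $A=B=C=0$ of the next result.

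\begin{thm}\label{thm:cubic}
Let $\Gamma$ be a countable group of polynomial automorphisms of $S$ which preserves $\varpi$ and contains $D_x,D_y,D_z$. Let $J$ be the smallest closed invariant set containing every point with a coordinate in $(-2,2)$. Suppose that
\begin{equation}\label{eqn:disc}
\Delta(x,y)=(xy+C)^2-4(x^2+y^2-Ax-By-\mu)
\end{equation}
takes a value outside $[0,\infty)$ on $[-2,2]^2$. Then the conclusions of Theorem \ref{thm:all} hold on $S$.
\end{thm}

The hypothesis holds as soon as one of $A,B,C,\mu$ is not real. For $A=B=C=0$ we have $\Delta=(4-x^2)(4-y^2)+4(\mu-4)$, and the hypothesis says exactly that $\tau\notin[2,\infty)$.

\medskip

\noindent{\bf Remark.} We do not treat $\tau\in[2,\infty)$. For $|\tau+2|\le12$ we do not prove that $H$ has full measure in $S_\tau\setminus\BB_\tau$. That would require, among other things, excluding rotation domains of pseudo-Anosov classes; compare the discussion in \cite[\S5]{rrquestions}.

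\medskip

A Dehn twist moves almost every complex character to infinity, so the twist arguments used for real characters do not apply directly. We use Hopf's argument for random compositions, as in \cite{dk}, applied to local pieces of mapping classes. The combination of Ledrappier's invariance principle with large holomorphic stable curves follows Cantat and Dujardin \cite{cd}. Quasiconformality of stable holonomy was used in \cite{bls}, and the stretching by twists near an elliptic trace in \cite{rr}. Lemma \ref{lem:branch} is a complex counterpart of the hyperbolicity of real trace maps at large coupling \cite{casdagli}, in the form of the crossed mappings of \cite{hov}.

In \S\ref{s:prelim} we fix the setting, define $H$ and state three propositions about it. In \S\ref{s:proofs} we deduce the theorems and then prove the propositions. The appendix, \S\ref{s:appendix}, contains two lemmas on intersections with laminations.

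\section{Preliminary setting and formulations}\label{s:prelim}

Unless the torus is mentioned, $S$ is any surface (\ref{eqn:cubic}) and $\Gamma$ is as in Theorem \ref{thm:cubic}. The surface is irreducible and has finitely many singular points. We write $\DD_r=\{w\in\CC:|w|<r\}$ and $\DD=\DD_1$. A set is {\it almost contained} in another if the difference is null.

\vskip 5pt

\textbf{The Farey graph.} Two elements of $\Omega$ are {\it neighbors} if they intersect once. The traces of three mutual neighbors form a point of $S_\tau$, and $\Gamma$ is transitive on ordered pairs of neighbors. The neighbors of $X\in\Omega$ form a sequence $(Y_n)_{n\in\ZZ}$ in which $Y_n$ and $Y_{n+1}$ are neighbors, and their traces satisfy $y_{n-1}+y_{n+1}=xy_n$. For $p\in S_\tau$, let $\Omega_p(2)$ be the set of curves whose trace at $p$ has modulus at most $2$. This set spans a connected subgraph; see \cite[Theorem 1]{bowditch} and \cite[Theorem 3.1]{twz}.

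\vskip 5pt

\textbf{Twist coordinates.} For fixed $x=2\cosh L\ne\pm2$, equation (\ref{eqn:cubic}) defines a conic with center $(y_c,z_c)$, where $2y_c-xz_c=B$ and $2z_c-xy_c=C$. Define $K$ by
\[
(4-x^2)K^2=\mu+Ax-x^2+\tfrac12(By_c+Cz_c).
\]
Then $K^2$ is a rational function of $x$ which tends to $1$ at infinity. Call $x$ {\it regular} if $x\ne\pm2$ and $K\ne0$; this excludes finitely many values. For regular $x$ the conic is parametrized by
\begin{equation}\label{eqn:conic}
y=y_c+2K\cosh t,\qquad z=z_c+2K\cosh(t+L),\qquad t\in\CC/2\pi i\ZZ .
\end{equation}
Over a small disk of regular values, $(L,t)$ are coordinates on $S$, and
\begin{equation}\label{eqn:twist}
D_x(L,t)=(L,t+2L),\quad 2z-xy-C=4K\sinh L\sinh t,\quad \varpi=dL\wedge dt .
\end{equation}
The same holds with $y$ or $z$ in the role of $x$.

A {\it disk} in $S$ is a holomorphic map from some $\DD_r$ to $S$. It {\it crosses} an interval $I\subset(-2,2)$ {\it in $x$} if $x$ is non-constant on it and takes a value in $I$.

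\begin{lem}\label{lem:twist}
Let $f,f'$ be disks in $S$ on which $x$ is non-constant.
\begin{itemize}
\item[(a)] If $f$ crosses the open interval $I$ in $x$, then the closure of the union of the images of the disks $D_x^nf$ contains the conic $\{x=x_0\}$ for some regular $x_0\in I$.
\item[(b)] If $x\circ f$ and $x\circ f'$ have a common value in $(-2,2)$, then $D_x^nf$ meets $f'$ transversally for all large $n$.
\end{itemize}
\end{lem}

\begin{proof}
In either case the values in question form a nonempty open subset of $(-2,2)$. Choose among them a regular $x_0=2\cosh L_0$ which is not a critical value of $x\circ f$ or $x\circ f'$. A piece of $f$ is then a graph $t=\sigma(L)$, and its image under $D_x^n$ is $t=\sigma(L)+2nL$. Since $L_0$ is imaginary, there is a bounded sequence $c_n\equiv-2nL_0-\sigma(L_0)$ modulo $2\pi i$. Substitute $L=L_0+(w+c_n)/2n$. The resulting maps $w\mapsto(L,t)$ converge to $w\mapsto(L_0,w)$, locally uniformly on $\CC$. This proves (a). It also proves (b), because $f'$ meets the conic $\{x=x_0\}$ transversally.
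\end{proof}

\textbf{Fat laminations.} Let $(u,v)$ be a holomorphic chart from an open subset of $S$ onto $\DD^2$. Consider pairwise disjoint graphs $v=h_s(u)$, called {\it leaves}, where $h_s:\DD\to\DD$ is holomorphic, $h_s(0)=s$, and $s$ ranges over a set $\Sigma$. This is a holomorphic motion of $\Sigma$. By the extended $\lambda$-lemma \cite{slodkowski}, \cite[Chapter 12]{aim}, every holomorphic motion over $\DD$ extends to a jointly continuous holomorphic motion of $\CC$, whose time $u$ map is a $\frac{1+|u|}{1-|u|}$-quasiconformal homeomorphism. Quasiconformal maps preserve null sets. So Fubini's theorem gives
\begin{equation}\label{eqn:ac}
\text{the map }(u,s)\mapsto(u,h_s(u))\text{ and its inverse preserve null sets.}
\end{equation}
We call the union of the leaves a {\it fat lamination} if $\Sigma$ is nonempty and compact, and each of its nonempty relatively open subsets has positive area. Every measurable subset of $\CC$ is, up to a null set, a countable union of such sets $\Sigma$. The group $\Gamma$ takes fat laminations to fat laminations.

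\vskip 5pt

\textbf{Random compositions and the set $H$.} Fix a countable base of the smooth part of $S$ consisting of relatively compact coordinate balls. Suppose that $V$ is one of them, $\gamma\in\Gamma$, and $\overline V\cap\gamma\overline V=\emptyset$. The corresponding {\it swap} is the volume-preserving involution equal to $\gamma$ on $V$, to $\gamma^{-1}$ on $\gamma V$, and to the identity elsewhere. Enumerate the swaps as $f_1,f_2,\dots$, and let $U_k$ be the relatively compact open set of points moved by at least one of $f_1,\dots,f_k$.

Let $\omega=(\omega_0,\omega_1,\dots)$ be a sequence of independent uniform elements of $\{1,\dots,k\}$, with law $\mathbf P$, and put $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$. The map
\[
\Phi(\omega,p)=\bigl((\omega_1,\omega_2,\dots),f_{\omega_0}(p)\bigr),\qquad p\in U_k,
\]
preserves the finite measure $\mathbf P\times\vol$. Multiplying the group elements used at the successive steps, we write $f^n_\omega(p)=\gamma_np$ with $\gamma_n=\gamma_n(\omega,p)\in\Gamma$. We call $(\gamma_n)$ the {\it itinerary} of $(\omega,p)$. The exponent
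\[
\chi_k(\omega,p)=\lim_{n\to\infty}\frac1n\log\|d\gamma_n(p)\|
\]
exists almost everywhere. Since $\varpi$ is preserved, $\chi_k\ge0$ and the other Lyapunov exponent is $-\chi_k$. We define
\[
H=\bigcup_{k\ge1}\Gamma\cdot\{p\in U_k:\ \chi_k(\omega,p)>0\text{ with positive probability}\}.
\]

An {\it invariant field} on a $\Gamma$-invariant set is a measurable family of probability measures $\nu_p$, on the spaces of complex lines in $T_pS$, with $d\gamma(p)_*\nu_p=\nu_{\gamma p}$ almost everywhere for each $\gamma\in\Gamma$. The theorems rest on the following three statements.

\begin{prop}\label{prop:field}
The set $S\setminus H$ carries an invariant field.
\end{prop}

\begin{prop}\label{prop:nofield}
If $\Delta$ takes a value outside $[0,\infty)$ on $[-2,2]^2$, then $S$ carries no invariant field.
\end{prop}

\begin{prop}\label{prop:leaves}
Let $E\subset H$ have positive volume and be invariant under a normal subgroup $\Gamma'$ of finite index in $\Gamma$. Then at least two of the coordinates $x,y,z$ have the following property. For every open interval $I\subset(-2,2)$, some fat lamination almost contained in $E$ has a leaf which crosses $I$ in that coordinate.
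\end{prop}

\section{{\bf Proofs of the theorems}}\label{s:proofs}

We first deduce Theorem \ref{thm:main} from Theorem \ref{thm:all} and Proposition \ref{prop:leaves}. We then deduce Theorem \ref{thm:cubic} from the propositions, which are proved last.

Consider the torus with $|\mu|>12$, and fix $R>2$ such that $|\mu|>2R^2+R^4/4$. For $|x|,|y|\le R$ we then have
\begin{equation}\label{eqn:R}
\Delta(x,y)\ne0\qquad\text{and}\qquad|\mu-x^2|>2R^2 .
\end{equation}
Over this bidisk, $S_\tau$ consists of two graphs $z=\frac12(xy+\delta(x,y))$, one for each holomorphic square root $\delta$ of $\Delta$. If $(x,y_0,y_1)$ lies on the graph given by $\delta$, the recurrence for the neighbors gives
\begin{equation}\label{eqn:yn}
y_n=y_0\cosh nL+\delta(x,y_0)\,\frac{\sinh nL}{2\sinh L}.
\end{equation}
Here $\cosh nL$ and $\sinh nL/\sinh L$ are polynomials in $x=2\cosh L$.

\begin{lem}\label{lem:branch}
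Fix $n\ge2$ and $\delta$. Every solution $(x,y_0,y_n)\in\DD_R^3$ of {\rm(\ref{eqn:yn})} belongs to a family of solutions $x=\Psi(y_0,y_n)$, where $\Psi:\DD_R^2\to\DD_2$ is holomorphic.
\end{lem}

\begin{proof}
Consider a solution with $|x|,|y_0|,|y_n|\le R$. Eliminating $\delta$ gives
\begin{equation}\label{eqn:relation}
y_0^2+y_n^2-2y_0y_n\cosh nL=(\mu-x^2)\,\frac{\sinh^2nL}{\sinh^2L}.
\end{equation}
If $x=\pm2$, the left side has modulus at most $4R^2$, and the right side has modulus greater than $8R^2$. So $x\ne\pm2$.

Write $L=a+ib$ with $a$ real and $0\le b\le\pi$; then $b$ is a continuous function of $x$. We have $|\cosh nL\pm1|=\cosh na\pm\cos nb$, and the product of these two numbers is $|\sinh nL|^2$. By the maximum principle in $y_0$ and $y_n$, the left side of (\ref{eqn:relation}) has modulus at most
\[
2R^2\max_{\theta\in\RR}|\cos\theta-\cosh nL|=2R^2(\cosh na+|\cos nb|).
\]
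Together with (\ref{eqn:R}), this yields
\[
\cosh na-|\cos nb|<|\sinh L|^2=\sinh^2a+\sin^2b .
\]
Since $\cosh na\ge1+2\sinh^2a$ and $|x|^2=4(\sinh^2a+\cos^2b)$, we conclude that
\begin{equation}\label{eqn:trap}
|x|^2<4|\cos nb| .
\end{equation}

Thus $|x|<2$, and $x$ lies in one of the disjoint open sets
\[
P_j=\{x\in\DD_R:|nb-j\pi|<\pi/2\},\qquad 0\le j\le n .
\]
In particular no solution has $x\in\partial P_j$. So the number of solutions $x\in P_j$, counted with multiplicity, is independent of $(y_0,y_n)\in\DD_R^2$. For $y_0=y_n=0$ the solutions are the simple zeros $2\cos(j\pi/n)$, $0<j<n$, of $\sinh nL/\sinh L$. Hence this number is $0$ or $1$. When it is $1$, the solution depends holomorphically on $(y_0,y_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:all}, it suffices to show that $S_\tau\setminus\BB_\tau\subset J$ and that $O=S_\tau\setminus(\BB_\tau\cup H)$ is null. Trace functions are open maps. So the characters with a simple trace in $[-2,2]$ lie in $J$, and they form a null set. Let $p\notin\BB_\tau$ be any other character.

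The graph spanned by $\Omega_p(2)$ is infinite and connected. It is also locally finite. Indeed, the neighbors of one of its vertices have traces $2K\cosh(t+nL)$, where $\Re L\ne0$, and $K\ne0$ by (\ref{eqn:R}). Hence it contains a geodesic ray $X_0,X_1,\dots$, with traces $x_0,x_1,\dots$ at $p$. The curves $X_{i-1}$ and $X_{i+1}$ are at least two steps apart in the sequence of neighbors of $X_i$. Lemma \ref{lem:branch} therefore provides maps $\Psi_i:\DD_R^2\to\DD_2$ with $x_i=\Psi_i(x_{i-1},x_{i+1})$ for $i\ge1$.

Give $\DD_R$ its Poincar\'e metric, and products the maximum metric. By the Schwarz lemma each $\Psi_i$ is $(2/R)$-Lipschitz. So for $N\ge2$ and $w\in\DD_R$, the system
\[
x_0(w)=x_0,\qquad x_i(w)=\Psi_i\bigl(x_{i-1}(w),x_{i+1}(w)\bigr)\quad(0<i<N),\qquad x_N(w)=w
\]
has a unique solution. It is holomorphic in $w$, and $x_i(x_N)=x_i$. The distances $d_i$ from $x_i(w)$ to $x_i$ satisfy $d_0=0$ and $d_i\le(2/R)\max(d_{i-1},d_{i+1})$. By induction $d_i\le(2/R)d_{i+1}$. As $d_{N-1}$ is bounded, $d_1\to0$ uniformly in $w$ when $N\to\infty$.

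Let $g_N(w)$ be the character with traces $x_0$ and $x_1(w)$ on $X_0$ and $X_1$ which depends holomorphically on $w$ and equals $p$ at $w=x_N$. Since $\Delta\ne0$ on $\DD_R^2$, the square root $\delta$ used at each $X_i$ cannot change with $w$. By induction, $X_i$ has trace $x_i(w)$ at $g_N(w)$ for all $i\le N$. We obtain the following.
\begin{itemize}
\item[(1)] The map $g_N$ sends $\DD_R$ univalently into the conic $\{\tr X_0=x_0\}$. It sends a point of $\overline{\DD}_2$ to $p$, and its image shrinks to $p$ as $N\to\infty$.
\item[(2)] There are $\theta_N\in\Gamma$ such that $\theta_Ng_N(w)$ has first two coordinates $w$ and $x_{N-1}(w)$. These maps are uniformly bounded, so along a subsequence they converge to a disk $f$ whose first coordinate is $w$.
\end{itemize}
In particular $p=\lim g_N(0)$ lies in $J$.

By Proposition \ref{prop:leaves} and a cyclic permutation, there is a fat lamination $\LL$, almost contained in $H$, with a leaf crossing $(-2,2)$ in $x$. Suppose that $O$ has positive volume. By Fubini's theorem and the Lebesgue density theorem we may choose $p\in O$ as above with two further properties, for every $X\in\Omega$. First, $p$ is a density point of $O$ in the level curve of $\tr X$ through $p$. Second, this curve meets the null set $\Gamma(\LL\setminus H)$ in zero area.

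By (1), the first property and the Koebe distortion theorem,
\[
\area\{w\in\DD_2:g_N(w)\notin O\}\longrightarrow0 .
\]
On the other hand, by Lemma \ref{lem:twist}(b), a leaf of $D_x^m\LL$ meets $f|_{\DD_2}$ transversally for some $m$. By Lemma \ref{lem:area}, the area of $\{w\in\DD_2:\theta_Ng_N(w)\in D_x^m\LL\}$ stays bounded away from zero along the subsequence. By the second property, $g_N(w)\in H$ for almost every $w$ in this set. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:all} and \ref{thm:cubic}]
Propositions \ref{prop:field} and \ref{prop:nofield} show that $H$ has positive volume.

A probability measure on the projective line of $T_pS$ may have one or two atoms of mass at least $\frac12$. If it has none, it has a conformal barycenter, that is, a Hermitian metric on $T_pS$ in which $\varpi$ has norm one. So Proposition \ref{prop:field} gives (iii).

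For (i) we may assume that the subgroup $\Gamma'$ is normal. Let $E,E'\subset H$ be $\Gamma'$-invariant sets of positive volume. Some coordinate, say $x$, satisfies Proposition \ref{prop:leaves} for both. Choose a fat lamination $\LL$, almost contained in $E$, with a leaf crossing $(-2,2)$ in $x$. The values of $x$ on this leaf cover an open interval $I\subset(-2,2)$. Choose $\LL'$, almost contained in $E'$, with a leaf crossing $I$ in $x$. Take $n$ large with $D_x^n\in\Gamma'$. By Lemmas \ref{lem:twist}(b) and \ref{lem:two}, the set $D_x^n\LL\cap\LL'$ has positive volume. Hence so does $E\cap E'$, which proves (i).

Uniqueness follows. Another set satisfying (i) and (iii) is almost equal to $H$ or almost disjoint from it. In the second case the two complements almost cover $S$, so $S$ carries an invariant field, contrary to Proposition \ref{prop:nofield}.

Near a smooth point $p\notin J$, the coordinates of all elements of $\Gamma$ omit $(-2,2)$. By Montel's theorem, $d\gamma_n(p)$ is bounded whenever $\gamma_np$ is bounded, so the exponents at $p$ vanish. Thus $H\subset J$.

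Let $J'\subset J$ be the support of $\vol|_H$, a closed invariant set. By (\ref{eqn:ac}) it contains every leaf of $\LL$. By Lemma \ref{lem:twist}(a) it contains a conic $\{x=x_0\}$ with $x_0$ regular. On this conic $y$ and $z$ take all values. Applying the lemma again, we find that $J'$ contains the conics $\{y=c\}$ and $\{z=c\}$ for dense sets of $c\in(-2,2)$, and then likewise the conics $\{x=c\}$. The coordinates are open maps on $S$, so $J'=J$. By ergodicity almost every orbit in $H$ meets each member of a countable base of $J'$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:field}]
We use Ledrappier's invariance principle (\cite{ledrappier}; see also \cite[Chapter 7]{viana}), in the following form. Let $\Phi$ preserve a probability measure on a standard Borel space, and let $G$ be a measurable cocycle in $\mathrm{GL}(d,\RR)$ with $G^{\pm1}$ bounded. Suppose that all its Lyapunov exponents vanish almost everywhere. Then the conditional measures $m_q$ of any invariant lift of the measure to the projective bundle satisfy $G(q)_*m_q=m_{\Phi(q)}$ almost everywhere. The map $\Phi$ need not be invertible.

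Put $O=S\setminus H$, and trivialize the real tangent bundle by measurable orthonormal frames. Let $\mathcal F$ be the set of measurable families $(\nu_p)_{p\in O}$ of probability measures on $\RR P^3$. It is a convex weak-$*$ compact subset of the dual of $L^1(O;C(\RR P^3))$, and each swap acts on it affinely and continuously. So the average of $f_1,\dots,f_k$ has a fixed point $\nu\in\mathcal F$. This means that $m_{(\omega,p)}=\nu_p$ defines an invariant lift of $\mathbf P\times\vol|_{O\cap U_k}$.

The exponents vanish over $O$. By the invariance principle, $\nu$ is fixed by each of $f_1,\dots,f_k$. By compactness, some element of $\mathcal F$ is fixed by all swaps. It is $\Gamma$-invariant, since the fixed set of a nontrivial automorphism is null. Sending each real line to its complex span gives an invariant field.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nofield}]
An invariant field, integrated against $\vol$, gives a $\Gamma$-invariant measure $m$ on the bundle of complex tangent lines which projects to $\vol$. We estimate the measure of one set in two incompatible ways, in the manner of a mass transport argument.

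Choose a point of $S$ whose coordinates $x,y\in(-2,2)$ are regular and satisfy $\Delta(x,y)\notin[0,\infty)$. Near it, use the twist coordinates $(L,t)$ for $x=2\cosh L$ and $(M,s)$ for $y=2\cosh M$. The values $L_*,M_*$ at the chosen point are imaginary, and we take $0<\Im L_*<\pi$. By (\ref{eqn:conic}) and (\ref{eqn:twist}),
\[
\frac{\partial M}{\partial t}=\frac{2z-xy-C}{4\sinh L\sinh M}=\frac{\pm\sqrt\Delta}{4\sinh L\sinh M},
\]
which is not real at this point. Hence $(L,M)$ are coordinates on a small closed bidisk $V=\{|L-L_*|\le r,\ |M-M_*|\le r\}$. On $V$ we have $t=g(L,M)$, and $g_M=\partial g/\partial M$ stays away from the real axis. For small $\eta>0$ put
\[
R_\eta=\{M:|\Re M|<\eta,\ |\Im(M-M_*)|\le r/2\}.
\]
Let $\EE_\eta$ be the set of tangent lines, based at points of $V$ with $M\in R_\eta$, on which $|dL|\le|dM|$.

{\it Upper bound.} The slope $ds/dM$ is bounded on $\EE_\eta$, uniformly in $\eta$, and $D_y$ increases it by $2$. So for a fixed large integer $e$, the sets $D_y^{ej}\EE_\eta$, $j\in\ZZ$, are disjoint. For $0\le j\le1/\eta$ they lie over a region $\{M\in R_\eta,\ |\Re s|\le\text{constant}\}$, whose volume is $O(\eta)$. Therefore
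\begin{equation}\label{eqn:upper}
m(\EE_\eta)=O(\eta^2).
\end{equation}

{\it Lower bound.} Consider pairs of integers $(n,k)$ for which $|n|$ is a sufficiently large prime and $|\pi ik/n-L_*|<r/2$. Since $r$ is small, $0<k/n<1$. For $M,M'$ within $r$ of $M_*$, the contraction principle gives a unique solution $L=L_{n,k}(M,M')$, within $r$ of $L_*$, of
\begin{equation}\label{eqn:link}
2nL-2\pi ik=g(L,M')-g(L,M).
\end{equation}
It is holomorphic, with
\begin{equation}\label{eqn:dL}
L_{n,k}(M,M)=\frac{\pi ik}{n},\qquad \frac{\partial L_{n,k}}{\partial M'}=\frac{g_M(L,M')}{2n+O(1)} .
\end{equation}
Equation (\ref{eqn:link}) says that $D_x^n$ maps the point $(L,M)\in V$ to the point $(L,M')\in V$. Let $Q_{n,k}\subset V$ be the set of points $(L_{n,k}(M,M'),M)$ with $M,M'\in R_\eta$. Then $D_x^nQ_{n,k}=Q_{-n,-k}$. The parametrization of $Q_{n,k}$ by $(M,M')$ is injective, and $\varpi=g_M\,dL\wedge dM$. So
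\[
\vol(Q_{n,k})\ge c\,\eta^2/n^2,
\]
with $c>0$ independent of $n$, $k$ and $\eta$.

Differentiating (\ref{eqn:link}) shows that $|dL|\le\max(|dM|,|dM'|)$ on every tangent vector, because $|n|$ is large. Thus each tangent line over $Q_{n,k}$ either lies in $\EE_\eta$ or is mapped into $\EE_\eta$ by $D_x^n$. By invariance of $m$,
\begin{equation}\label{eqn:pair}
m(\EE_\eta|_{Q_{n,k}})+m(\EE_\eta|_{Q_{-n,-k}})\ge c\,\eta^2/n^2 .
\end{equation}

We claim that $\vol(Q_{n,k}\cap Q_{n',k'})=o(\eta^2)$ as $\eta\to0$, for distinct pairs with $n,n'$ of the same sign. Fix an imaginary $M$, and let $M'$ move along the imaginary axis. Since $g_M$ stays away from $\RR$, (\ref{eqn:dL}) shows that $L_{n,k}(M,M')$ traces a real analytic graph over an interval of values of $\Re L$. This graph passes through $\pi ik/n$. As $|n|$ and $|n'|$ are prime, $k/n\ne k'/n'$. The two graphs therefore differ at $\Re L=0$, and their compact parts $|M'-M_*|\le r/2$ meet in a finite set.

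Now let $M\in R_\eta$. The slices of $Q_{n,k}$ and $Q_{n',k'}$ at $M$ lie within $O(\eta)$ of the two arcs belonging to $i\Im M$. The area of their intersection is thus $O(\eta)$ uniformly, and $o(\eta)$ for each fixed $\Im M$. Integrating over $R_\eta$ proves the claim, by dominated convergence.

Summing (\ref{eqn:pair}) over any finite set of pairs with $n>0$, we get
\[
\liminf_{\eta\to0}\ \frac{2m(\EE_\eta)}{\eta^2}\ \ge\ c\sum_{(n,k)}\frac1{n^2}.
\]
For each large prime $n$, the number of admissible $k$ is at least a fixed multiple of $n$. The sum of the reciprocals of the primes diverges, so the right side can be made arbitrarily large. This contradicts (\ref{eqn:upper}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:leaves}]
We will find a point $p$ at which any two of $dx,dy,dz$ are independent, a line in $T_pS$, and a sequence of fat laminations almost contained in $E$ with the following property. Each has a leaf, parametrized by $\iota_j:\DD\to S$, such that
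\begin{equation}\label{eqn:long}
\iota_j(0)=p,\qquad \iota_j'(0)\text{ lies in the given line},\qquad |\iota_j'(0)|\to\infty .
\end{equation}
This suffices. At least two of $dx,dy,dz$ are nonzero on the line. By Landau's theorem, holomorphic functions on $\DD$ which omit $I$ and have a given value at $0$ have bounded derivative at $0$. So for large $j$ the leaf $\iota_j$ crosses $I$ in each of these two coordinates.

The independence condition holds almost everywhere, and we will obtain (\ref{eqn:long}) for a set of $p$ of positive volume. We may therefore replace $E$ by a translate. So assume that, for some $k$ and some $\lambda>0$, the set of $(\omega,p)$ with $p\in E$ and $\chi_k(\omega,p)>\lambda$ has positive measure.

{\it Stable disks.} The steps of an itinerary come from a finite subset of $\Gamma$, and the orbit stays in a compact subset of the smooth part of $S$. The stable manifold theorem \cite[Theorem 5.1]{ruelle} therefore applies. For almost every $(\omega,p)$ with $\chi_k>\lambda$, it gives $\alpha,\beta,\kappa>0$ such that
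\[
W(\omega,p)=\{q:\dist(q,p)<\alpha,\ \dist(\gamma_nq,\gamma_np)\le\beta e^{-\lambda n}\text{ for all }n\ge0\}
\]
is an embedded real surface, tangent at $p$ to the contracted Oseledets line, and
\begin{equation}\label{eqn:contract}
\dist(\gamma_nq,\gamma_nq')\le\kappa e^{-\lambda n}\dist(q,q')\qquad\text{for }q,q'\in W(\omega,p).
\end{equation}
Here $\gamma_n=\gamma_n(\omega,p)$, and all the data depend measurably on $(\omega,p)$. At any point of $W(\omega,p)$ the exponentially contracted vectors form a complex subspace, which is proper because $\varpi$ is preserved. So $W(\omega,p)$ is a holomorphic curve.

The swaps $f_1,\dots,f_k$ are discontinuous only along finitely many compact real hypersurfaces, whose $\varepsilon$-neighborhood has volume $O(\varepsilon)$. By the Borel--Cantelli lemma, almost surely $\gamma_np$ never lies on them, and is at distance at least $n^{-2}$ from them for large $n$. By (\ref{eqn:contract}), all points of $W(\omega,p)$ close enough to $p$ have the same itinerary as $p$.

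Using a countable family of charts, we find one chart $(u,v)$ onto $\DD^2$ and a set $\Lambda$ of positive measure with the following properties. For $(\omega,p)\in\Lambda$ we have $p\in E$ and $|u(p)|,|v(p)|<\frac12$. The curve $W(\omega,p)$ contains a graph $\ell(\omega,p)$ over $\DD$ through $p$, all of whose points lie in $U_k$ and have the itinerary of $p$. The numbers $\alpha,\beta,\kappa$ are bounded above and below on $\Lambda$. By Poincar\'e recurrence we may also assume that each point of $\Lambda$ returns to $\Lambda$ infinitely often.

For fixed $\omega$ these graphs are disjoint or equal. Indeed, if $\ell(\omega,p)$ and $\ell(\omega,p')$ meet, they have the same itinerary, and $\gamma_n$ maps both into an $O(e^{-\lambda n})$-neighborhood of $\gamma_np$. At a large return time $n$ of $(\omega,p)$, both images therefore lie in the embedded curve $W(\Phi^n(\omega,p))$. So the two graphs share an open piece, and coincide. In particular (\ref{eqn:ac}) applies to the family of graphs belonging to $\omega$.

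{\it Hopf's argument.} Let $c(q)$ record which of the finitely many $\Gamma$-translates of $E$ contain $q$. For $\gamma\in\Gamma$ we have $c(q)=c(q')$ if and only if $c(\gamma q)=c(\gamma q')$. By Lusin's theorem there are increasing compact sets $Z_j$, with union of full measure in $U_k$, on each of which $c$ is continuous. Call $(\omega,q)$ {\it good} if, for some $j$, the sequence $f^n_\omega(q)$ visits $Z_j$ with frequency greater than $\frac12$. By the ergodic theorem almost every pair is good.

Suppose that $q\in\ell(\omega,p)$, and that $(\omega,p)$ and $(\omega,q)$ are good. For some $j$ there are arbitrarily large $n$ with both $\gamma_np$ and $\gamma_nq$ in $Z_j$. Their distance tends to zero, so $c(\gamma_np)=c(\gamma_nq)$ for some $n$. Hence $c(p)=c(q)$.

By (\ref{eqn:ac}), for almost every $\omega$, almost every point of almost every graph is good, and the remaining graphs cover a null set. Consequently, for almost every $\omega$ and almost every $p$ with $(\omega,p)\in\Lambda$,
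\begin{equation}\label{eqn:leaf}
\ell(\omega,p)\text{ is a leaf of a fat lamination on which }c=c(p)\text{ almost everywhere.}
\end{equation}

{\it Pulling back.} The maps $f^n_\omega$ preserve volume. So for almost every $\omega$ and almost every $p$ with $(\omega,p)\in\Lambda$, statement (\ref{eqn:leaf}) also holds at every return $\Phi^n(\omega,p)\in\Lambda$. Apply $\gamma_n^{-1}$ to the lamination obtained at time $n$. On its image $c=c(p)$ almost everywhere, so the image is almost contained in $E$.

The leaf $\ell(\Phi^n(\omega,p))$ has a parametrization by $\DD$, centered at $\gamma_np$, whose derivative at $0$ is bounded below independently of $n$. Its image under $\gamma_n^{-1}$ is tangent at $p$ to the contracted line. By (\ref{eqn:contract}), the derivative of this image at $0$ is at least a constant times $e^{\lambda n}$. This is (\ref{eqn:long}).
\end{proof}

\section{Appendix: Two intersection lemmas}\label{s:appendix}

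We prove here the two consequences of the $\lambda$-lemma which were used in \S\ref{s:proofs}.

\begin{lem}\label{lem:area}
Let $\LL$ be a fat lamination, and let the disks $\varphi_n$ converge locally uniformly to a disk $\varphi$ which meets a leaf transversally at $\varphi(w_0)$. Then, for every neighborhood $N$ of $w_0$,
\[
\liminf_{n\to\infty}\ \area\bigl(N\cap\varphi_n^{-1}(\LL)\bigr)>0 .
\]
\end{lem}

\begin{proof}
Apply a M\"obius transformation to $u$, and subtract from $v$ the function defining the leaf. We may then assume that the leaf is $\{v=0\}$ and that $\varphi(w_0)$ is the origin. Label the leaves again by $s=h_s(0)$. By quasiconformality, the set of labels still has positive area in every neighborhood of $0$.

For small $\varepsilon$ and large $n$, the function $v\circ\varphi_n$ has an inverse branch $\DD_\varepsilon\to N$, and these branches converge to an inverse branch of $v\circ\varphi$. The corresponding piece of $\varphi_n$ is a graph $u=a_n(v)$ with $|a_n|<\frac18$. The set $\Sigma'$ of labels for which $|h_s|\le\varepsilon/2$ on $\overline\DD_{1/2}$ has positive area.

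For $s\in\Sigma'$ and $\zeta\in\DD_2$, Rouch\'e's theorem gives a unique solution $u\in\DD_{1/2}$ of $u=\zeta a_n(h_s(u))$. Put $\Theta_{n,\zeta}(s)=h_s(u)$. This is holomorphic in $\zeta$ and equals $s$ at $\zeta=0$. It is injective in $s$ because the leaves are disjoint. By the extended $\lambda$-lemma, $\Theta_{n,1}$ extends to a $3$-quasiconformal homeomorphism of $\CC$.

These homeomorphisms converge on $\Sigma'$ to an injective map, so they and their inverses lie in a compact family of quasiconformal maps. Such a family is uniformly absolutely continuous with respect to area on bounded sets \cite[Chapter 13]{aim}. Hence the area of $\Theta_{n,1}(\Sigma')$ is bounded below. The inverse branches carry this set into $N\cap\varphi_n^{-1}(\LL)$, and their derivatives are bounded below on $\overline\DD_{\varepsilon/2}$.
\end{proof}

\begin{lem}\label{lem:two}
If two fat laminations $\LL,\LL'$ have leaves $\ell,\ell'$ which meet transversally, then $\LL\cap\LL'$ has positive volume.
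\end{lem}

\begin{proof}
Every leaf of $\LL'$ close to $\ell'$ meets $\ell$ transversally. By Lemma \ref{lem:area}, applied to a constant sequence, it meets $\LL$ in positive area. The labels of these leaves form a set of positive area. The lemma follows from (\ref{eqn:ac}) and Fubini's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aim}
K. Astala, T. Iwaniec and G. Martin,
\emph{Elliptic partial differential equations and quasiconformal mappings in the plane},
Princeton University Press, 2009.
\bibitem{bls}
E. Bedford, M. Lyubich and J. Smillie,
\emph{Polynomial diffeomorphisms of $\CC^2$. IV: The measure of maximal entropy and laminar currents},
Invent. Math. {\bf 112} (1993), 77--125.
\bibitem{bowditch}
B. H. Bowditch,
\emph{Markoff triples and quasi-Fuchsian groups},
Proc. London Math. Soc. (3) {\bf 77} (1998), 697--736.
\bibitem{cantat}
S. Cantat,
\emph{Bers and H\'enon, Painlev\'e and Schr\"odinger},
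Duke Math. J. {\bf 149} (2009), 411--460.
\bibitem{cd}
S. Cantat and R. Dujardin,
\emph{Random dynamics on real and complex projective surfaces},
J. Reine Angew. Math. {\bf 802} (2023), 1--76.
\bibitem{cdm}
S. Cantat, C. Dupont and F. Martin-Baillon,
\emph{Dynamics on Markov surfaces: classification of stationary measures},
preprint, 2024.
\bibitem{cantatloray}
S. Cantat and F. Loray,
\emph{Holomorphic dynamics, Painlev\'e VI equation and character varieties},
arXiv:0711.1579.
\bibitem{casdagli}
M. Casdagli,
\emph{Symbolic dynamics for the renormalization map of a quasiperiodic Schr\"odinger equation},
Comm. Math. Phys. {\bf 107} (1986), 295--318.
\bibitem{cms}
D. Chasteen-Boyd, S. Maloni and S. Schlich,
\emph{Dynamics and geometry of character varieties for surface groups},
arXiv:2607.06473.
\bibitem{dk}
D. Dolgopyat and R. Krikorian,
\emph{On simultaneous linearization of diffeomorphisms of the sphere},
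Duke Math. J. {\bf 136} (2007), 475--505.
\bibitem{goldman2003}
W. M. Goldman,
\emph{The modular group action on real ${\rm SL}(2)$-characters of a one-holed torus},
Geom. Topol. {\bf 7} (2003), 443--486.
\bibitem{goldman2006}
W. M. Goldman,
\emph{Mapping class group dynamics on surface group representations},
Proc. Sympos. Pure Math. {\bf 74}, Amer. Math. Soc., 2006, 189--214.
\bibitem{htz}
H. Hu, S. P. Tan and Y. Zhang,
\emph{A new identity for $\SLtwoC$-characters of the once punctured torus group},
arXiv:1402.3904.
\bibitem{hov}
J. H. Hubbard and R. W. Oberste-Vorth,
\emph{H\'enon mappings in the complex domain II},
in: Real and complex dynamical systems, Kluwer, 1995, 89--132.
\bibitem{ledrappier}
F. Ledrappier,
\emph{Positivity of the exponent for stationary sequences of matrices},
Lecture Notes in Math. {\bf 1186}, Springer, 1986, 56--73.
\bibitem{mcshane}
G. McShane,
\emph{A remarkable identity for lengths of curves},
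Ph.D. Thesis, University of Warwick, 1991.
\bibitem{ngtan}
S. P. K. Ng and S. P. Tan,
\emph{The complement of the Bowditch space in the $\SLtwoC$ character variety},
Osaka J. Math. {\bf 44} (2007), 247--254.
\bibitem{rr}
J. Rebelo and R. Roeder,
\emph{Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlev\'e 6},
arXiv:2104.09256.
\bibitem{rrquestions}
J. Rebelo and R. Roeder,
\emph{Questions about the dynamics on a natural family of affine cubic surfaces},
arXiv:2307.10962.
\bibitem{ruelle}
D. Ruelle,
\emph{Ergodic theory of differentiable dynamical systems},
Publ. Math. IH\'ES {\bf 50} (1979), 27--58.
\bibitem{slodkowski}
Z. S{\l}odkowski,
\emph{Holomorphic motions and polynomial hulls},
Proc. Amer. Math. Soc. {\bf 111} (1991), 347--355.
\bibitem{twz}
S. P. Tan, Y. L. Wong and Y. Zhang,
\emph{Generalized Markoff maps and McShane's identity},
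Adv. Math. {\bf 217} (2008), 761--813.
\bibitem{viana}
M. Viana,
\emph{Lectures on Lyapunov exponents},
Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
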